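\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\mm}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\title{Nearby cycles and sums of a prime and a power in $\F_q[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A prime of $\F_q[t]$ is a monic irreducible polynomial. We prove the analogues for $\F_q[t]$ of Conjectures H and L of Hardy and Littlewood, and their extension to $k$-th powers, for every $q$ that is odd, prime to $k$ and large in terms of $k$. Namely, every monic $h$ of large degree such that $x^k-h$ is irreducible is the sum of a prime and a $k$-th power of smaller degree, in the predicted number of ways. The field is fixed and may be a prime field. We deduce this from a Bateman--Horn formula that is uniform over polynomials whose coefficients are as large as their values. The main step is a cohomological vanishing theorem, obtained by stratifying the nearby cycles at infinity by configuration spaces.
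\end{abstract}

\section*{Introduction}

A {\it prime} of $\F_q[t]$ is a monic irreducible polynomial. Hardy and Littlewood \cite[Conjectures H and L]{HL} predicted that every large integer other than a square is a prime plus a square, and that every large integer other than a cube is a prime plus a cube. They also predicted the number of representations. In $\F_q[t]$ these conjectures concern the prime values of $h-x^k$, a polynomial whose constant term is as large as the values themselves. The closest known results are as follows, $p$ being the characteristic.

\begin{enumerate}
\item (Almost all integers) Davenport and Heilbronn \cite{DH} showed that almost every positive integer is a prime plus a $k$-th power.
\item (Growing field) If the degrees are fixed and $q\to\infty$, then prime values of separable polynomials are counted by Entin's form \cite{En} of the Bateman--Horn conjecture \cite{BH}.
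\item (Linear polynomials) Sawin and Shusterman \cite{SS1} counted prime pairs for $p$ odd and $q>685090p^2$. Gou, Wang and Xu \cite{GWX} recently obtained the Goldbach and prime pair asymptotics over sufficiently large fixed fields of odd order, including prime fields. Goldbach's conjecture in large degree over $\F_2$ is announced in \cite{MCM}.
\item (Quadratic polynomials) Sawin and Shusterman \cite{SS2} proved the quadratic Bateman--Horn conjecture for $p$ odd and $q>2^{10}3^2\mathrm e^2p^4$. For large $q$ and arguments of norm $X$ they allow coefficients of norm almost $X^2$.
\end{enumerate}

Conjecture H requires coefficients of norm $X^2$ and slightly more. As far as we know, it has not been proved over any fixed finite field, and neither has Conjecture L. In this paper we prove both for large $q$ (theorem~\ref{th_power}).

As in \cite{SS2}, we expand the von Mangoldt function as a sum over divisors. The small divisors give the main term. The large ones contribute the trace of Frobenius on the cohomology of a sheaf, and we show that this cohomology vanishes in a linearly growing range of top degrees (theorem~\ref{th_van}). The difficulty is that the curve $x^k=h$ is not fixed: its genus, and the numbers of its branch points and singular points, can be comparable with $\deg h$. Our argument is arranged so that the range of vanishing depends on none of these.

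Several ingredients come from earlier work. Passing to infinity by Artin's theorem is a standard strategy, see \cite{SS2}, and vanishing cycles are applied to M\"obius sums in \cite{Sa}. Configuration spaces with sign coefficients are the building blocks of Vassiliev's resolutions of discriminants \cite{Va}. Our nearby cycles behave like the factorisable perverse sheaves of \cite{KS}, although in characteristic $p$ they factorise only in a weak sense (lemma~\ref{l_prod}). Proposition~\ref{p_conf} is an \'etale relative of the vanishing theorems of \cite{GKR} and \cite{ES}, in which information about a few points yields a linear range.

\medskip

To state the results, set $|g|=q^{\deg g}$. Let $\theta(g)$ be $\deg g$ if $g$ is irreducible (not necessarily monic) and $0$ otherwise. If $F\in\F_q[t,x]$ has $r$ irreducible factors and $\rho_F(P)$ roots modulo the prime $P$, its {\it singular series} is
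$$\fS(F)=\lim_{d\to\infty}\prod_{\deg P\le d}\Big(1-\frac{\rho_F(P)}{|P|}\Big)\Big(1-\frac1{|P|}\Big)^{-r}.$$

\begin{theorem}\label{th_power}
For every $k\ge2$ there are $q_1$ and $n_1$ with the following property. Let $q\ge q_1$ be odd and prime to $k$, and let $h\in\F_q[t]$ be monic. Let $n$ be the largest integer with $kn<\deg h$, and assume $n\ge n_1$. Denote by $R_k(h)$ the number of $f$ of degree $\le n$ such that $h-f^k$ is prime.

Then $R_k(h)>0$ if and only if $x^k-h$ is irreducible over $\F_q(t)$. In this case
$$R_k(h)=\fS(x^k-h)\,\frac{q^{n+1}}{\deg h}\,(1+\delta),\qquad|\delta|\le q^{-n/(400k^2)},$$
and there is a representation in which $f$ is irreducible too.
\end{theorem}

For $k=2$, respectively $k=3$, the condition on $h$ says that it is not a square, respectively not a cube.

Let $F=a_0x^k+a_1x^{k-1}+\dots+a_k$ with $a_j\in\F_q[t]$ and $a_0\ne0$. Given $n\ge1$, we call $e=\max_j(\deg a_j-jn)$ the {\it excess} of $F$. We say $F$ is {\it $n$-admissible} if the $a_j$ have no common factor, $F$ has no multiple roots in $\overline{\F_q(t)}$, and $e\le n/(200k)$.

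\begin{theorem}\label{th_unif}
For every $k\ge1$ there are $q_0$ and $n_0$ with the following property. Let $q\ge q_0$ be odd, let $n\ge n_0$, and let $F$ be $n$-admissible of degree $k$ in $x$, with irreducible factors $F_1,\dots,F_r$. Then $\fS(F)$ exists and is positive, and
$$\sum_{\deg f\le n}\theta(F_1(f))\cdots\theta(F_r(f))=\fS(F)\,q^{n+1}(1+\delta),\qquad|\delta|\le q^{-n/(400k^2)}.$$
\end{theorem}

The point of theorem~\ref{th_unif} is that $n_0$ does not depend on $F$. For instance, choosing $n$ so that $F$ is $n$-admissible gives a Linnik type bound for the first prime value.

\begin{corollary}
Let $q\ge q_0$ be odd, and let $F$ have coprime coefficients and no multiple roots. If $n$ is at least $n_0$, $200k\deg a_0$ and all $(\deg a_j)/j$, $j\ge1$, then there is an $f$ of degree $\le n$ for which all $F_i(f)$ are irreducible.
\end{corollary}

{\bf Remark.} The Bateman--Horn formula can fail for inseparable polynomials \cite{CCG}, and we do not treat these; this is why $q$ is prime to $k$ in theorem~\ref{th_power}. The parity of $q$ matters only in lemma~\ref{l_double}. The method gives nothing for small $q$.

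\medskip

In section~\ref{s_van} we prove the vanishing theorem. Section~\ref{s_prel} deals with exponential sums and the singular series, and in section~\ref{s_primes} we deduce theorems~\ref{th_unif} and~\ref{th_power}. Appendix~\ref{app} contains background material on $\ell$-adic sheaves. The table below lists notation used throughout.

\begin{center}
\begin{tabular}{|c|l|}
\hline
$\kk$ & an algebraic closure of $\F_q$\\ \hline
$V$ & the affine space of polynomials of degree $\le n$\\ \hline
$B(T,d)$ & the space of reduced divisors of degree $d$ on a smooth curve $T$\\ \hline
$\tp(X,K)$ & the largest $i$ such that $H^i_c(X,K)\ne0$\\ \hline
$\per K$ & $\max_i(i+\dim\supp\cH^iK)$\\ \hline
$X^0$ & the fibre $\eps=0$ of a scheme $X$ over the $\eps$-line\\ \hline
\end{tabular}
\end{center}

Sheaves and complexes are constructible with coefficients in $\overline{\mathbb Q}_\ell$, $\ell\ne p$. Cohomology is taken over $\kk$, and Tate twists are omitted. We identify varieties related by a finite bijective morphism, since they have the same \'etale site.

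\section{The vanishing theorem}\label{s_van}

A divisor of $F(f)$ can be viewed as a part $\beta$ of the intersection of the curve $F=0$ with the graph of $f$. As $f$ tends to infinity in $V$, the graph breaks up into the section at infinity and the vertical lines over the roots of $f$. So at infinity $\beta$ becomes a colouring of the roots of $f$ by subsets of the fibres of the curve.

If many roots are multiple or lie at branch points, a dimension count gives the vanishing we want. Otherwise we freeze these roots and let the other coloured roots move. The frozen roots see the moving ones only through a residue class to a small modulus, which we remove using characters. What remains is a statement about configuration spaces, and we start with that. In section~\ref{ss_sheaf} we define our sheaf, in section~\ref{ss_local} we describe its nearby cycles locally, and in section~\ref{ss_strat} we carry out the stratification.

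\subsection{Configuration spaces}\label{ss_conf}

Let $C\subset\PP^1$ be open and non-empty, and let $T\to C$ be a finite \'etale cover with $\gamma$ connected components, some of which are declared {\it odd}. Let $\cL$ be a rank one local system on $T$. Descend $\cL^{\boxtimes d}$ to $B(T,d)$ and twist it by the sign of the permutation of the points in the odd components. We denote the result by $\cN_d$, and its derived direct image on $\Sym^dT$ by $\cE_d$. Let $W_d(T)\subset\Sym^dT$ be the open set of divisors whose part over each point of $C$ has the form $0$, $y$ or $2y$ with $y\in T$.

\begin{Prop}\label{p_conf}
We have $\tp(W_d(T),\cE_d)\le 5d/3+\gamma$.
\end{Prop}

The genus, the punctures and the ramification of $\cL$ do not enter this bound.

{\bf Proof.} We use induction on $d$, for all $C,T,\cL$ at once; the case $d=0$ is clear. Let $\bar T\to\PP^1$ be the smooth completion of $T$, and let $T^+\subset\bar T$ be the largest open set to which $\cL$ extends as a local system. Then $\cN_d$ extends to $B(T^+,d)$. Let $\bar\cE_d$ be its derived direct image on $\Sym^d\bar T$. The complement of $B(T^+,d)$ is a Cartier divisor, so $\per\bar\cE_d\le d$. By the K\"unneth formula, $\bar\cE_d$ pulls back to $\bar\cE_c\boxtimes\bar\cE_{d-c}$ on the space of pairs of disjoint divisors.

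We have
\begin{equation}\label{e_whole}
\tp(\Sym^d\bar T,\bar\cE_d)\le d+\gamma .
\end{equation}
Indeed, the cohomology in question is $H^*(B(T^+,d),\cN_d)$, a direct summand of the cohomology of the ordered configuration space with coefficients in $\cL^{\boxtimes d}$. The ordered configuration space of $d'\ge1$ points on a connected smooth curve is affine over the curve, so it is a union of two affine open sets. By Artin's theorem its cohomology vanishes above degree $d'+1$. Taking the product over the components gives (\ref{e_whole}).

Call a non-zero divisor on $\bar T$ lying over a single point of $\PP^1$ {\it bad} unless it is $y$ or $2y$ with $y\in T$. For a complex $K$ on a variety set $\kappa(K)=\max_i(i+2\dim\supp\cH^iK)$. We claim that the restriction of $\bar\cE_c$ to the variety of bad divisors of degree $c$ satisfies
\begin{equation}\label{e_bad}
\kappa\le 5c/3-1 .
\end{equation}
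This variety has dimension $\le1$, and there are three cases.
\begin{itemize}
\item If $c=1$, the variety is finite. The stalks are in degree $0$ on $T^+$. They vanish off $T^+$, since a non-trivial character of inertia has no cohomology. So $\kappa\le0$.
\item If $c=2$, the bad divisors over $C$ are reduced and the stalks there are in degree $0$. There are finitely many other bad divisors, with stalks in degrees $\le2$. So $\kappa\le2$.
\item If $c\ge3$, then $\kappa\le\per\bar\cE_c+1\le c+1$.
\end{itemize}
This proves (\ref{e_bad}). Since $\kappa$ is additive for external products, (\ref{e_bad}) also holds on the variety $Q_c$ of divisors of degree $c\ge1$ that are sums of bad divisors over distinct points.

Stratify the complement of $W_d(T)$ in $\Sym^d\bar T$ by the total degree $c\ge1$ of the bad parts, which is upper semicontinuous. The stratum maps to $Q_c$. The fibres are the spaces $W_{d-c}(T')$, where $T'$ is $T$ with finitely many fibres removed. By the projection formula and induction, the stratum has no compactly supported cohomology above degree
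$$(5c/3-1)+5(d-c)/3+\gamma=5d/3+\gamma-1.$$
The proposition follows from this, (\ref{e_whole}) and the long exact sequence.$\clubsuit$

\subsection{The sheaf and its behaviour at infinity}\label{ss_sheaf}

In the rest of section~\ref{s_van}, $q$ is odd and $F=F_1\cdots F_r$ is $n$-admissible. Let $k_i$ and $e_i\ge0$ be the degree and the excess of $F_i$. We have $e=\sum e_i$, because $kn+e$ is the degree of $F$ when $t$ has weight $1$ and $x$ has weight $n$.

We view elements of $V$ as sections of $\mathcal O_{\PP^1}(n)$. Complete the total space of this bundle to a ruled surface, with fibre coordinate $x=x_1/x_0$, and let $Y_i$ be the closure there of the curve $F_i=0$. The coefficients of $F_i$, as sections of the bundles $\mathcal O(e_i+jn)$, have no common zero. So the disjoint union $Y=\bigsqcup Y_i$ has a finite flat projection $\pi:Y\to\PP^1$ of degree $k$.

Embed $V$ in $\PP^{n+1}=\{(f:\eps)\}$ by $f\mapsto(f:1)$, and set
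$$G(f,\eps)=\sum_ja_j\eps^jf^{k-j}\in H^0(\PP^1,\mathcal O(kn+e)).$$
The open set $\PP'$ where $G$ is not the zero section contains the hyperplane $H=\{\eps=0\}$. Over $\PP'$ the equation $x_0f=\eps x_1$ cuts out a flat family of finite subschemes $D\subset Y$. Up to sign, $G$ is the resultant of this equation and $F$. So $G$ vanishes on $D$, and $\pi_*D$ is the divisor of $G$.

Fix $\mm=(m_1,\dots,m_r)$ with $0\le m_i\le k_in+e_i$, and set $m=\sum m_i$. Let $Z$ be the scheme of pairs formed by a point of $\PP'$ and an effective cycle $\beta\le D$ of degree $m_i$ on each $Y_i$. It is the pullback of an addition map of symmetric powers of $Y$, so it is finite over $\PP'$.

On any symmetric power of $Y$, take the sign local system on the set of reduced cycles that avoid $\pi^{-1}(\infty)$, and let $\cM$ be its extension by zero. We write $\cM(\beta)$ for its pullback to a family of cycles $\beta$. For disjoint families we have $\cM(\beta+\beta')\cong\cM(\beta)\otimes\cM(\beta')$.

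Push $\cM(\beta)$ forward from $Z$ to $\PP'$, restrict to $V\cap\PP'$ and extend by zero to $V$. The resulting sheaf $\cF_\mm$ is defined over $\F_q$ and is pointwise of weight $0$. If $F(f)\ne0$, the trace of Frobenius at $f$ is
\begin{equation}\label{e_trace}
(-1)^m\sum_{b_i\mid F_i(f),\ \deg b_i=m_i}\mu(b_1)\cdots\mu(b_r),
\end{equation}
the $b_i$ being monic. The same holds over every finite extension of $\F_q$.

\begin{theorem}\label{th_van}
If $m\ge n$, then $\tp(V,\cF_\mm)\le 2n+2+2^k-n/(160k^2)$.
\end{theorem}

Choose distinct $z_0,\dots,z_n\in\kk$ at which $a_0\ne0$. Let $\Theta\subset\PP^1$ consist of these points, $\infty$, and the zeros of $a_0$ and of the discriminant of $F$. Over $C=\PP^1\setminus\Theta$ the map $\pi$ is \'etale and $x$ separates the points of each fibre. The hyperplane $H$ is stratified by the sets
$$H_l=\{\eps=0,\ f(z_0)=\dots=f(z_{l-1})=0,\ f(z_l)\ne0\},\qquad 0\le l\le n.$$

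Fix $l$ and a coordinate $\tau$ on $\PP^1$ with pole at $z_l$. In the chart $f(z_l)\neq0$ we normalise $f$ to be a monic polynomial of degree $n$ in $\tau$, so that $\eps$ becomes a coordinate. The section $a_0$ becomes a polynomial of degree $e$, which we rescale to be monic. Let $X$ be the open part of the chart where $G(z_l)\ne0$; it contains $H_l$. From now on we restrict $Z$ to $X$. Let $\Psi$ be the complex of nearby cycles of $\cM(\beta)$ on $Z^0$, and let $\Sigma\subset Z^0$ be the preimage of $H_l$. We have $\per\Psi\le n$.

\begin{Prop}\label{p_inf}
If $m\ge n$, then $\tp(\Sigma,\Psi)\le 2n+2^k-n/(160k^2)$.
\end{Prop}

{\bf Proof of theorem~\ref{th_van}, given proposition~\ref{p_inf}.} Let $j:V\to\PP^{n+1}$ be the inclusion. There is an exact sequence
$$H^{i-1}(H,Rj_*\cF_\mm)\to H^i_c(V,\cF_\mm)\to H^i(V,\cF_\mm).$$
The last group vanishes for $i>n+1$ by Artin's theorem. By parts 3 and 4 of proposition~\ref{p_std} we have $\tp(H_l,Rj_*\cF_\mm)\le\tp(\Sigma,\Psi)+1$ for each $l$.$\clubsuit$

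\subsection{Local structure of the nearby cycles}\label{ss_local}

Roots are always counted with multiplicity. Let $(f,\beta)\in Z^0$, and let $\zeta\in C$ be a root of $f$ of multiplicity $u$. The part of $D$ over $\zeta$ is $u\cdot\pi^{-1}(\zeta)$. Let $\beta_\zeta$ be the part of $\beta$ over $\zeta$. We say that $\zeta$ is
\begin{itemize}
\item {\it passive} if $u=1$ and $\beta_\zeta=0$;
\item {\it active of colour $J$} if $u\le2$ and $\beta_\zeta=uJ$ for a non-empty set $J\subset\pi^{-1}(\zeta)$.
\end{itemize}
All other roots, including those in $\Theta$, are {\it exceptional}. So an exceptional root is multiple or lies in $\Theta$.

\subsubsection{Clusters}

A {\it cluster} of $(f,\eps)\in X$ is a monic divisor $g$ of $G(f,\eps)$ that is prime to $G/g$. By Hensel's lemma, the scheme of triples $(f,\eps,g)$ with $g$ a cluster of degree $N$ is \'etale over $X$.

Suppose $N\le n$. Whether $g$ divides $G$ depends only on $\eps$ and $\bar f=f\bmod g$. So the scheme of triples is open in an affine bundle of rank $n-N$ over
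$$\{(g,\bar f,\eps)\mid \bar f\in\kk[\tau]/(g),\ G(\bar f,\eps)\equiv0\bmod g\}.$$
Let $X_N$ be its open image. It is smooth of relative dimension $N$ over the $\eps$-line.

The part $D_g$ of $D$ over the roots of $g$ is given by the equations $g=0$ and $x_0\bar f=\eps x_1$, since $G$ vanishes on it and $G/g$ is invertible. So $D_g$ descends to $X_N$. Let $Z_N\to X_N$ be the finite scheme of effective cycles $\beta\le D_g$ of all degrees, and let $\Psi_N$ be the nearby cycles of $\cM(\beta)$ on $Z^0_N$. We have $\per\Psi_N\le N$. A point of $Z_N^0$ determines the roots of $f$ in the cluster, with their multiplicities and types.

\begin{lemma}\label{l_prod}
Suppose $N_1+\dots+N_w\le n$. Let $\tilde Z$ be the scheme, \'etale over $Z$, of points of $Z$ together with pairwise coprime clusters $g_i$ of degrees $N_i$ such that $D'=D-\sum D_{g_i}$ is reduced and lies over $C$. Write $\beta=\beta'+\sum\beta_i$ accordingly. Then the natural map
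$$\varphi:\tilde Z\to Z_{N_1}\times_{\mathbb A^1}\dots\times_{\mathbb A^1}Z_{N_w}$$
to the fibre product over the $\eps$-line is smooth of relative dimension $n-\sum N_i$. The sheaf $\cM(\beta')$ is a local system, and on $\tilde Z^0$ we have
$$\Psi\cong\cM(\beta')\otimes\varphi^*(\Psi_{N_1}\boxtimes\dots\boxtimes\Psi_{N_w}).$$
\end{lemma}

{\bf Proof.} By the Chinese remainder theorem, the tuples $(f,\eps,g_1,\dots,g_w)$ form an open subset of an affine bundle of rank $n-\sum N_i$ over an open subset of the fibre product of the $X_{N_i}$. The family $D'$ is \'etale and avoids $\pi^{-1}(\infty)$. So the choice of $\beta'$ is \'etale and $\cM(\beta')$ is a local system. Finally, $\cM(\beta)\cong\cM(\beta')\otimes\bigotimes\cM(\beta_i)$, and we apply part 3 of proposition~\ref{p_std}.$\clubsuit$

\subsubsection{Double roots}

Suppose $2k\le n$. Let $U\subset Z^0_{2k}$ be the open set where the cluster consists of two active roots, and let $i:\Delta\to U$ be the locus where they coincide. The general bound for $\per(i^!\Psi_{2k})$ would be $2k+1$. The next lemma improves it by one, and it is here that the signs in $\cM$ produce cancellation.

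\begin{lemma}\label{l_double}
We have $\per(i^!\Psi_{2k})\le2k$.
\end{lemma}

{\bf Proof.} We work \'etale locally near a point with a double root $\zeta$ of colour $J$. There $D_g$ splits into pieces $D_y$ of degree $2$, one for each $y\in\pi^{-1}(\zeta)$, and $\beta=\sum_{y\in J}D_y$. So $Z_{2k}\to X_{2k}$ is \'etale. By smooth base change we may compute on $X$, where the bound to be proved is $n$.

Let $x=\alpha_y(\tau)$ be the branch of $Y$ through $y$. As $q$ is odd, $f-\eps\alpha_y$ has a unique critical point near $\zeta$, and it is non-degenerate. Let $v_y$ be the critical value. Then $D_y$ is obtained by extracting a square root of $v_y$, so $\cM(D_y)$ is the quadratic Kummer sheaf of $v_y$, extended by zero.

For $\eps=0$ all $v_y$ equal the critical value $v$ of $f$. The locus $\Delta$ is given by $v=0$, and $dv\ne0$ since we can add constants to $f$. At our point $\partial v_y/\partial\eps=-\alpha_y(\zeta)$, and these numbers are distinct. So for $y\ne y'$ the difference $v_y-v_{y'}$ is $\eps$ times a unit. The hypersurfaces $v_y=0$ are therefore smooth over the $\eps$-line and disjoint for $\eps\ne0$.

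On the generic fibre $\cM(\beta)$ has monodromy $-1$ around each hypersurface with $y\in J$. So its extension by zero coincides with its derived direct image, and $\cM(\beta)[n]$ is perverse and self-dual. The same is then true of its complex of nearby cycles, which we denote $K$. It suffices to show that $i^*K$ is perverse, as then so is $i^!K$.

Let $j$ be the inclusion of the complement of $\Delta$. The only obstruction is
$${}^p\cH^{-1}(i^*K)=\ker(j_!j^*K\to K).$$
Up to a shift, $j^*K$ is the $|J|$-th power of the quadratic Kummer sheaf of $v$. So the largest subobject of $j_!j^*K$ supported on $\Delta$ is $0$ for odd $|J|$, and the constant perverse sheaf on $\Delta$ for even $|J|$. If the kernel were non-zero, $\cH^{-n}K$ would thus be non-zero at a point of $\Delta$.

The stalk of $\cH^{-n}K$ is the space of sections of $\cM(\beta)$ over the Milnor fibre. The support of such a section is open and closed. The Milnor fibre is connected, because $\eps$ is smooth, and it meets $v_y=0$ for $y\in J$, where $\cM(\beta)$ vanishes. As $J\neq\varnothing$, the stalk is zero.$\clubsuit$

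\subsection{Proof of proposition~\ref{p_inf}}\label{ss_strat}

\subsubsection{The stratification}

Set $s=n/(4k)$. Let $\sigma$ be the number of roots of $f$ that are multiple or lie in $\Theta$. This function is upper semicontinuous, and its level sets have dimension $\le n-\sigma/2$. So the closed subset $\sigma>s$ of $\Sigma$ contributes only in degrees $\le 2n-s/2$, and we may discard it. On the rest we have
\begin{equation}\label{e_small}
k\sigma+e\le n/2 .
\end{equation}
The left hand side is the degree of the part of $D$ that does not lie over simple roots in $C$. So lemma~\ref{l_prod} applies to any clusters that together make up this part. Also, since $m\ge n$, there are at least $n/(2k)>s$ simple active roots.

An exceptional root stays exceptional under specialisation, so the number $c$ of exceptional roots is upper semicontinuous. On a level set of $c$, only two kinds of collision occur: between exceptional roots, and between two simple active roots of the same colour. So the number of active roots is locally constant there. Let $\Pi$ be the part of $\Sigma\cap\{\sigma\le s\}$ where both numbers have prescribed values. It suffices to bound $\tp(\Pi,\Psi)$.

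Let $\iota_a:\Pi^a\to\Pi$ be the locus with exactly $a$ distinct double active roots, and set $K_a=\iota_a^!(\Psi|_\Pi)$. Then $\Psi|_\Pi$ is an iterated extension of the complexes $R\iota_{a*}K_a$. Fix $a$ with $\Pi^a\ne\varnothing$. Set $\nu=c+2a$, and let $d$ be the number of simple active roots on $\Pi^a$. We have $\nu\le s\le d$.

Let $\tilde\Pi$ be the variety of points of $\Pi$ with $a$ of the double active roots marked. It is finite over $\Pi$, since a marked root cannot collide with anything. Let $T\to C$ be the \'etale cover formed by the non-empty subsets of the fibres of $\pi$; it has fewer than $2^k$ components. The unmarked active roots, with their colours, form a divisor $\xi\in W_d(T)$.

Write $f=f_1f_2$ and $\beta=\beta_1+\beta_2$, where $(f_2,\beta_2)$ is the part given by $\xi$. The pairs $(f_1,\beta_1)$ range over a variety $Q$ of dimension $\le n-d$. Then $\tilde\Pi$ is the open subset of $Q\times W_d(T)$ where
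\begin{itemize}
\item $f_1$ and $f_2$ are coprime;
\item $\xi$ has at most $(s-\nu)/2$ double points;
\item $\beta$ has multidegree $\mm$ (an open and closed condition).
\end{itemize}
The stratum $\Pi^a$ is the locus where $\xi$ is reduced, so $j:\Pi^a\to\tilde\Pi$ is an affine open embedding. Our task is to bound
$$\tp(\Pi,R\iota_{a*}K_a)=\tp(\tilde\Pi,Rj_*K_a).$$

\subsubsection{Many frozen roots}

\begin{lemma}\label{l_many}
We have $\per K_a\le n$ and $\tp(\tilde\Pi,Rj_*K_a)\le2n-\nu/2$.
\end{lemma}

{\bf Proof.} Near a point of $\Pi^a$ apply lemma~\ref{l_prod}, with one cluster formed by the exceptional roots and the zeros of $a_0$, and one cluster for each double active root. Let $E\subset Z^0_{kc+e}$ be the locus where the cluster is divisible by $a_0$, and the roots of $f$ in it are all exceptional and include $z_0,\dots,z_{l-1}$. Locally $\Pi=\varphi^{-1}(E\times U^a)$ and $\Pi^a=\varphi^{-1}(E\times\Delta^a)$. Hence
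$$K_a\cong\cM(\beta')\otimes\varphi^*\big(\Psi_{kc+e}|_E\boxtimes(i^!\Psi_{2k})^{\boxtimes a}\big).$$
The map $\varphi$ has relative dimension $n-(kc+e)-2ka$, so lemma~\ref{l_double} gives $\per K_a\le n$. The second assertion follows, since $j$ is affine and $\dim\tilde\Pi\le n-\nu/2$.$\clubsuit$

\subsubsection{Few frozen roots}

Let $f_0$ be the factor of $f$ formed by the exceptional and the marked roots. Then $g=a_0f_0^k$ is a cluster of degree $N=k\nu+e$, and it defines a map $\varphi:\tilde\Pi\to Z^0_N$. Let $\cL$ be the local system on $T$ given by the sign of the permutation of the set $J$, and declare a component odd if $|J|$ is odd. With these choices $\cM(\beta_2)$ on $\Pi^a$ is the pullback of $\cN_d$.

\begin{lemma}\label{l_shape}
There is a complex $\cG$ on $Z^0_N$, concentrated in degrees $\le N$, such that $Rj_*K_a\cong\cE_d\otimes\varphi^*\cG$ on $\tilde\Pi$.
\end{lemma}

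{\bf Proof.} Let $E'\subset Z_N^0$ be the locus where the cluster is divisible by $a_0$ and has $2a$ active and $c$ exceptional roots, the latter including $z_0,\dots,z_{l-1}$. Let $i':E''\to E'$ be the locus where all the active roots are double. Set $\cG=i'^!(\Psi_N|_{E'})$.

Apply lemma~\ref{l_prod} with a single cluster of degree $N$. The cluster $g$ identifies $\Pi^a$ with an open subset of the preimage of $E''$ in $\tilde Z^0$. Near this subset the preimages of $\Pi$ and $E'$ coincide, and so do those of $\Pi^a$ and $E''$. By smooth base change we get an isomorphism on the whole of $\Pi^a$:
$$K_a\cong\cN_d\otimes\varphi^*\cG .$$
The map $\Pi^a\to E''$ is smooth of relative dimension $n-N$. So by lemma~\ref{l_many} we have $\per\cG\le N$ on its open image. We restrict $\cG$ to this image and extend it by zero.

Now take a point of $\tilde\Pi$ with $a'$ unmarked double active roots, and use these as further clusters. By lemma~\ref{l_prod}, $\tilde\Pi$ is \'etale locally smooth over $E''\times U^{a'}$, and $\Pi^a$ is the preimage of $E''\times(U\setminus\Delta)^{a'}$. In particular $\varphi(\tilde\Pi)=\varphi(\Pi^a)$. Moreover, up to a local system that extends to $\tilde\Pi$, the sheaf $\cN_d$ is pulled back from $(U\setminus\Delta)^{a'}$. By the K\"unneth formula, the natural map
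$$Rj_*\cN_d\otimes\varphi^*\cG\to Rj_*(\cN_d\otimes\varphi^*\cG)$$
is an isomorphism. Finally, $Rj_*\cN_d$ is the pullback of $\cE_d$, because $\tilde\Pi$ is open in $Q\times\Sym^dT$.$\clubsuit$

\begin{lemma}\label{l_few}
We have $\tp(\tilde\Pi,Rj_*K_a)\le2n-(s-\nu)/3+3N+2^k$.
\end{lemma}

{\bf Proof.} Fix a point of $Q$ and let $W$ be the fibre of $\tilde\Pi$ over it. Let $T'$ be $T$ minus the fibres over the roots of $f_1$. Then $W$ is a union of components of $W_d(T')$, minus a closed subset of dimension $\le d-(s-\nu)/2$.

Consider the connected group $\Gamma=(\kk[\tau]/(g))^\times$ of dimension $N$, and the map
$$\varrho:\Sym^dT'\to\Gamma,\qquad\xi\mapsto f_2\bmod g .$$
On $W$ the map $\varphi$ depends only on $\bar f=f_1\varrho(\xi)$. So $\varphi^*\cG=\varrho^*\cG'$ there, for a complex $\cG'$ on $\Gamma$ in degrees $\le N$.

Let $\cK$ be a character sheaf on $\Gamma$ (see appendix~\ref{app}). The map $\varrho$ takes sums of divisors to products, so $\varrho^*\cK$ is the descent of $\cL_1^{\boxtimes d}$ for a rank one local system $\cL_1$ on $T'$. Thus $\cE_d\otimes\varrho^*\cK$ is the complex of section~\ref{ss_conf} for $\cL\otimes\cL_1$. Proposition~\ref{p_conf} and the bound $\per\cE_d\le d$ give
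$$\tp(W,\cE_d\otimes\varrho^*\cK)\le\max\Big(\frac{5d}3+2^k,\ 2d-\frac{s-\nu}2+1\Big)\le 2d-\frac{s-\nu}3+2^k,$$
where we used $d\ge s$.

By lemma~\ref{l_char}, the complex $R(\varrho|_W)_!\cE_d$ vanishes above the same degree. Tensoring with $\cG'$ and taking compactly supported cohomology on $\Gamma$ adds at most $N+2N$ to the degree. Passing from the fibres $W$ to $\tilde\Pi$ adds at most $2\dim Q\le2(n-d)$.$\clubsuit$

\smallskip

If $\nu\ge s/(20k)$, lemma~\ref{l_many} gives the bound $2n-s/(40k)$. Otherwise we use lemma~\ref{l_few}. Since $e\le s/50$, we have
$$\frac{s-\nu}3-3(k\nu+e)\ge s\Big(\frac13-\frac1{60}-\frac3{20}-\frac3{50}\Big)>\frac s{10}.$$
As $s/(40k)=n/(160k^2)$, this proves proposition~\ref{p_inf}, and with it theorem~\ref{th_van}.$\clubsuit$

\section{Preliminaries on exponential sums and the singular series}\label{s_prel}

From now on $F$ is $n$-admissible and $q$ is odd and large in terms of $k$. The letter $A$ denotes a constant that depends only on $k$ and may change from line to line. The constants implied by $O_k$ also depend only on $k$.

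\subsection{From extension fields to the ground field}

Fix a non-trivial additive character $\psi$ of $\F_q$.

\begin{lemma}\label{l_bomb}
Let $\Omega\subset\mathbb A^M$ be defined over $\F_q$ by $M'$ equations of degree $\le\delta$, and let $\lambda$ be a linear form, possibly zero. Set $S_u=\sum_{y\in\Omega(\F_{q^u})}\psi(\operatorname{Tr}\lambda(y))$. If $q^{-wu}S_u$ is bounded as $u\to\infty$, then $|S_1|\le(4\delta+9)^{M+M'}q^w$.
\end{lemma}

{\bf Proof.} By Bombieri's theorem \cite{Bo}, $\exp(\sum S_uz^u/u)$ is a rational function with at most $(4\delta+9)^{M+M'}$ zeros and poles in total. By assumption none of these lies in the disc $|z|<q^{-w}$. The number $S_1$ is a signed sum of their inverses.$\clubsuit$

\subsection{The singular series}

For a prime $P$ and $\mathbf u=(u_1,\dots,u_r)$ set
$$\Phi_P(\mathbf u)=\frac1{|P|}\sum_{x\bmod P}\ \prod_{i:\,P\mid F_i(x)}(1-u_i^{\deg P}),\qquad\Phi=\prod_P\Phi_P=\sum_\mm c_\mm\mathbf u^\mm .$$

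\begin{lemma}\label{l_sing}
The limit $\fS(F)$ exists, we have $\fS(F)\ge A^{-n}$, and
$$\Big|(-1)^r\sum_{m\le n}m_1\cdots m_rc_\mm-\fS(F)\Big|\le A^nq^{1/4-n/(4k)} .$$
\end{lemma}

{\bf Proof.} Let $\kappa_i\le k_i$ be the number of geometric components of the curve $F_i=0$; Frobenius permutes them cyclically. The closure of this curve in $\PP^1\times\PP^1$ has bidegree $(O_k(n),k_i)$. So the genera of its components, and the numbers of its branches at singular points and at infinity, are $O_k(n)$. We have $\rho_{F_i}(P)\le k_i$ for all $P$, and Weil's bound gives
$$d\sum_{\deg P=d}\rho_{F_i}(P)=\kappa_i1_{\kappa_i\mid d}\,q^d+O_k(nq^{d/2}).$$

Suppose all $|u_i|\le R=q^{1/(4k)}$, and let $\deg P=d$. Then $\Phi_P=1+O_k(q^{-3d/4})$. Moreover,
$$\Phi_P=1-q^{-d}\sum_i\rho_{F_i}(P)u_i^d$$
unless $P$ is one of the $O_k(n)$ primes dividing the resultant of two factors of $F$. Hence
$$\sum_{\deg P=d}\log\Phi_P=-\sum_i\frac{\kappa_i1_{\kappa_i\mid d}}d\,u_i^d+E_d(\mathbf u),\qquad E_d=O_k(nq^{-d/4}).$$
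So $\Phi$ continues to the polydisc $|u_i|\le R$ as
$$\Phi=\exp(E)\prod_i(1-u_i^{\kappa_i}),\qquad E=\sum_dE_d=O_k(n).$$
Cauchy's inequality gives $|c_\mm|\le A^nq^{1/4}R^{-m}$. So we may complete the sum in the lemma with the stated error. The complete sum is
$$(-1)^r\partial_1\cdots\partial_r\Phi(\mathbf 1)=\kappa_1\cdots\kappa_r\exp E(\mathbf 1)\ge A^{-n}.$$

It remains to identify this number. We have $\Phi_P(\mathbf 1)=1-\rho_F(P)/|P|$. As $d\to\infty$,
$$-\sum_{\deg P\le d}\log\Big(1-\frac1{|P|}\Big)-\sum_{j\le d}\frac1j\to0\quad\text{and}\quad\sum_{j\le d}\frac{1-\kappa_i1_{\kappa_i\mid j}}j\to\log\kappa_i,$$
the first formula being Mertens' theorem for $\F_q[t]$. So $\fS(F)=\kappa_1\cdots\kappa_r\exp E(\mathbf 1)$.$\clubsuit$

\section{Prime values}\label{s_primes}

\subsection{Large divisors and prime powers}

For $0\le m_i\le k_in+e_i$ set
$$S_\mm=\sum_{\deg f\le n}\ \sum_{b_i\mid F_i(f),\ \deg b_i=m_i}\mu(b_1)\cdots\mu(b_r).$$
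There are at most $k$ polynomials $f$ with $F(f)=0$, and each is a root of just one $F_i$. The sum of $\mu$ over the monic polynomials of a given degree is $1$, $-q$ or $0$. So these $f$ contribute at most $A^nq$ to $S_\mm$.

\begin{lemma}\label{l_large}
If $m\ge n$, then $|S_\mm|\le A^nq^w$, where $w=n+1+2^{k-1}-n/(320k^2)$.
\end{lemma}

{\bf Proof.} Consider the same sum over $\F_{q^u}$. By (\ref{e_trace}), the trace formula, Deligne's bound on weights \cite[3.3.1]{De} and theorem~\ref{th_van}, it is at most $q^{wu}$ times a constant independent of $u$.

We now write it in the form required by lemma~\ref{l_bomb}. For a monic $b$ of positive degree we have Ramanujan's formula
$$\mu(b)=\sum_{\deg y<\deg b,\ (y,b)=1}\psi(\text{the coefficient of }t^{\deg b-1}\text{ in }y),$$
and likewise over $\F_{q^u}$ with $\psi\circ\operatorname{Tr}$. The condition $(y,b)=1$ means that $yy'-1=by''$ for unique $y',y''$ of degree $<\deg b$. The condition $b_i\mid F_i(f)$ means that $F_i(f)=b_ib_i'$ for a unique $b_i'$ of degree $\le k_in+e_i-m_i$. In terms of coefficients these are $O_k(n)$ equations of degree $\le k+1$ in $O_k(n)$ variables, and the phase is linear.$\clubsuit$

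\begin{lemma}\label{l_pp}
There are at most $A^nq^{n/2+1}$ polynomials $f$ of degree $\le n$ for which some $F_i(f)$ is a non-zero constant times $P^j$, with $P$ prime and $j\ge2$.
\end{lemma}

{\bf Proof.} Let $V_i\subset V\cap\PP'$ be the locus where $F_i(f)$ has no simple root. Having a reduced point over $C$ is an open condition on $D\cap Y_i$. So if $(f:0)$ lies in the closure of $V_i$, then every zero of $f$ on $\PP^1$ is multiple or lies in $\Theta$. The closure therefore meets the hyperplane $H$ in dimension $\le n/2$, which gives $\dim V_i\le n/2+1$.

For $f$ as in the lemma we can write $F_i(f)=cg_1^2g_2^3$ and $cc'=1$, with $g_1,g_2$ monic and $c,c'$ constants. Fix the degrees of $g_1$ and $g_2$. We get $O_k(n)$ equations of degree $\le\max(k,6)$ in $O_k(n)$ variables. The variety they define is quasi-finite over $V$, with image in the union of $V_i$ and a finite set. So it has dimension $\le n/2+1$. Apply lemma~\ref{l_bomb} with $\lambda=0$, and sum over $i$ and the degrees.$\clubsuit$

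\subsection{Proof of theorem~\ref{th_unif}}

For $g\ne0$ the von Mangoldt function is $\Lambda(g)=-\sum_{b\mid g}\mu(b)\deg b$. By lemma~\ref{l_pp} and the remark on the roots of $F$, the sum in theorem~\ref{th_unif} differs by at most $A^nq^{n/2+1}$ from
$$(-1)^r\sum_\mm m_1\cdots m_rS_\mm .$$
If $m\le n$, the polynomials $f$ are equidistributed modulo $b_1\cdots b_r$, so $S_\mm=q^{n+1}c_\mm$. We apply lemma~\ref{l_sing} to these terms and lemma~\ref{l_large} to the others. Dividing by $\fS(F)q^{n+1}\ge A^{-n}q^{n+1}$, we obtain
$$|\delta|\le A^nq^{2^{k-1}-n/(320k^2)} .$$
This is at most $q^{-n/(400k^2)}$ once $q$ and $n$ are large in terms of $k$.$\clubsuit$

\subsection{Proof of theorem~\ref{th_power}}

The polynomial $x^k-h$ has no multiple roots, as $q$ is prime to $k$. Its excess is $\deg h-kn\le k$, so it is $n$-admissible for $n\ge200k^2$. For $\deg f\le n$ the polynomial $h-f^k$ is monic of degree $\deg h$.

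If $x^k-h$ is irreducible, the sum in theorem~\ref{th_unif} equals $R_k(h)\deg h$, which gives the formula for $R_k(h)$. Applying the same theorem to $x(x^k-h)$, which has the same excess, we get a representation with $f$ irreducible.

If $x^k-h$ is reducible, note that all its roots have absolute value $|h|^{1/k}>|f|$ at infinity. So each of its irreducible factors takes a non-constant value at $f$, and $h-f^k$ is never prime.$\clubsuit$

\appendix

\section{Cohomological bounds and character sheaves}\label{app}

We first record the standard facts used in the main text. All varieties are over $\kk$.

\begin{Prop}\label{p_std}
\begin{enumerate}
\item We have
$$\tp(X,K)\le\max_i(i+2\dim\supp\cH^iK)\le\per K+\dim X.$$
For a morphism $X\to Q$ we have $\tp(X,K)\le2\dim Q+\max_{y\in Q}\tp(X_y,K)$.
\item (Artin's theorem) If $X$ is affine, then $H^i(X,K)=0$ for $i>\per K$. The number $\per$ does not increase under restriction, under $Rj_*$ for an affine open embedding $j$, or on passing from the generic fibre to nearby cycles. It is additive for external products. A smooth surjective pullback raises it by the relative dimension.
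\item The functors $Rj_*$, $i^!$ and nearby cycles commute with smooth pullback, with tensoring by local systems, and with external products (taken over the base curve in the case of nearby cycles). Nearby cycles preserve perversity and commute with duality and proper direct images.
\item Let $\eps$ be a function on $X$, and let $K$ be a complex on the open set $j:\{\eps\ne0\}\to X$, with nearby cycles $\Psi K$. Then $\tp(S,Rj_*K)\le\tp(S,\Psi K)+1$ for every locally closed $S\subset X^0$.
\end{enumerate}
\end{Prop}

{\bf Proof.} Part 1 follows from the usual spectral sequences and proper base change. For parts 2 and 3 see \cite[4.1, 4.2 and 4.4]{BBD} and \cite[4.2, 4.5 and 4.7]{Il}. For part 4, note that $Rj_*K|_{X^0}=R\Gamma(I,\Psi K)$, where the inertia group $I$ has $\ell$-cohomological dimension one.$\clubsuit$

\smallskip

A {\it character sheaf} on a connected commutative affine algebraic group $\Gamma$ is a rank one local system $\cK$ whose pullback under multiplication is $\cK\boxtimes\cK$. The next lemma is a weak form of Fourier inversion, in the spirit of \cite{GL} and \cite{FFK}. We include a proof of the version we need.

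\begin{lemma}\label{l_char}
If $\tp(\Gamma,K\otimes\cK)\le a$ for all character sheaves $\cK$, then $\cH^iK=0$ for $i>a$.
\end{lemma}

{\bf Proof.} Let $\Gamma=\mathbb G_a$. The Fourier transform of $K$, taken without shift, lies in degrees $\le a$. Transforming again gives a complex in degrees $\le a+2$. Up to a reflection this complex is $K[-2]$, by \cite[1.2.2.1]{La}.

Let $\Gamma=\mathbb G_m$. Let $i$ be maximal with $\cH=\cH^iK\ne0$, and suppose $i>a$. The groups $H^1_c(\cH\otimes\cK)$ and $H^2_c(\cH\otimes\cK)$ survive in the hypercohomology spectral sequence, so they vanish for all $\cK$. The quotient $\cH'$ of $\cH$ by its punctual part thus has Euler characteristic zero. By the Grothendieck--Ogg--Shafarevich formula it is a tame local system. If it were non-zero, it would have a Kummer sheaf as a quotient, and some $H^2_c(\cH'\otimes\cK)$ would be non-zero. So $\cH$ is punctual. For all but finitely many $\cK$ we have $H^2_c(\cH^{i-1}K\otimes\cK)=0$. Then $H^0_c(\cH\otimes\cK)\ne0$ survives, a contradiction.

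In general we use induction on $\dim\Gamma$. Choose a subgroup $\Gamma_1$ isomorphic to $\mathbb G_a$ or $\mathbb G_m$, and let $\varpi:\Gamma\to\Gamma/\Gamma_1$ be the quotient map. For every $\cK$ the complex $R\varpi_!(K\otimes\cK)$ satisfies the hypothesis, so it lies in degrees $\le a$. Its stalks are the compactly supported cohomology of $K\otimes\cK$ on the cosets of $\Gamma_1$.

It remains to check that the character sheaves used in the two basic cases extend from $\Gamma_1$ to $\Gamma$. A subgroup $\mathbb G_m$ is a direct factor. An Artin--Schreier sheaf on $\mathbb G_a$ comes, via the Lang isogeny, from a character of the group of points over a finite field, and this character extends to the points of $\Gamma$.$\clubsuit$

\end{document}
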